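\documentclass[11pt,oneside]{amsart}
\usepackage{amssymb,enumerate,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\J}{\mathbb J}
\newcommand{\Z}{\mathcal Z}
\newcommand{\E}{\mathcal E}
\newcommand{\e}{\varepsilon}
\newcommand{\z}{\zeta}
\newcommand{\db}{\bar\partial}
\renewcommand{\O}{\mathcal O}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\mat}[1]{\begin{pmatrix}#1\end{pmatrix}}
\newcommand{\sm}[1]{\left(\begin{smallmatrix}#1\end{smallmatrix}\right)}

\begin{document}
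\title[The CD-kernel through all phase transitions]{Global Asymptotics for the Christoffel-Darboux Kernel through All Phase Transitions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kriecherbauer, Schubert, Sch\"uler and Venker gave a global formula, with error of order $1/N$, for the Christoffel-Darboux kernel of a unitary ensemble with a convex analytic potential and soft edges. We remove every hypothesis except analyticity. Our formula is uniform on arbitrary bounded sets of analytic potentials, and its error can be made smaller than any prescribed power of $1/N$. It therefore remains valid while cuts merge, are born, or meet a hard edge, at singularities of any order and at any speed. The same estimates give a sharp uniform error bound for the sine kernel approximation. They also yield a list that contains every local scaling limit of a bounded sequence of analytic potentials.
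\end{abstract}
\maketitle

\section{Introduction}

The eigenvalues of a unitary ensemble form a determinantal point process, so all their statistics are encoded in one function of two variables. For $N\times N$ Hermitian matrices with spectrum in an interval $J$ and density proportional to $e^{-N\operatorname{tr}V}$, this function is the Christoffel-Darboux kernel
\[
K_{N,V}(x,y)=\sum_{j<N}p_j(x)p_j(y)\,e^{-\frac N2(V(x)+V(y))},
\]
where the polynomials $p_j$ are orthonormal for $e^{-NV}$ on $J$. Kriecherbauer, Schubert, Sch\"uler and Venker \cite[Theorem 1.3]{KSSV} found an explicit $\R^2$-valued function $k$ such that
\begin{equation}\label{old}
K_{N,V}(x,y)=\frac{k_1(x)k_2(y)-k_2(x)k_1(y)}{x-y}+k(y)^T\O(N^{-1})\,k(x)
\end{equation}
for bounded $x,y$, uniformly under small perturbations of $V$. They assume that $V$ is analytic and convex and that both spectral edges are soft. Unbounded arguments were treated under additional assumptions in \cite{EKS}, and complete expansions at regular edges are given in \cite{LMZ}.

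Convexity excludes phase transitions. For one fixed analytic $V$, global asymptotics of the orthogonal polynomials are known without it \cite{DKMVZ}, with error $\O(N^{-1})$ for regular $V$ and a weaker error for singular $V$. Regularity is generic \cite{KM}, but the estimates degenerate as $V$ approaches a singular potential. This approach has been analyzed along particular families: for a closing gap \cite{BI,CK,CKV}, for singular edges \cite{CV,CIK}, and for the birth of a cut \cite{BL,Cl,Mo}. Closest to the present paper are Dai, Du and Lu \cite{DDL}, who treat multi-scaling limits at singular edges of every order, and Bertola, Lee and Mo \cite{BLM}, who construct perturbations whose newborn cuts carry a growing number of eigenvalues. We know of no earlier result that covers a full neighborhood of an arbitrary singular potential.

The paper has three aims.
\begin{itemize}
\item Theorem \ref{main} extends \eqref{old} to all analytic potentials, uniformly on bounded sets and to any order in $1/N$.
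\item Theorem \ref{bulk} gives the sharp uniform error in the sine kernel approximation.
\item Theorem \ref{class} shows that no tuning of $V$ with $N$ produces local limits other than the model kernels described below.
\end{itemize}

After an affine change of variable, the general assumption reads as follows.

\smallskip\noindent\textbf{(GA)} $J=[-1,1]$, and $V$ belongs to a bounded subset $\mathcal B$ of $X_D$.

\smallskip\noindent
Here $D$ is a complex neighborhood of $J$, and $X_D$ is the space of bounded holomorphic functions on $D$ that are real on $D\cap\R$, with the sup-norm. Constants $C,c>0$ depend only on $D$ and $\mathcal B$ unless stated otherwise.

We write $\sigma_1=\sm{0&1\\1&0}$, $\sigma_3=\sm{1&0\\0&-1}$ and $e_1=\sm{1\\0}$. Double signs refer to the upper and lower half-plane, and branches are principal. A function is \emph{real} if $F(\bar z)=\overline{F(z)}$. A matrix function $\Psi$ has the \emph{standard jump} on an interval if it is holomorphic off the interval, has determinant $1$, satisfies $\Psi_+=\Psi_-\sm{1&-i\\0&1}$ on it, and grows at most logarithmically at its endpoints. If $\Psi$ and $\tilde\Psi$ both have this property, then $\Psi\tilde\Psi^{-1}$ is holomorphic.

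For a weight $w$ with monic orthogonal polynomials $\pi_n$ and $h_n=\int\pi_n^2w$, put
\[
Y_n[w]=\mat{\pi_n&\hat\pi_n/2\pi\\ 2\pi\,\pi_{n-1}/h_{n-1}&\hat\pi_{n-1}/h_{n-1}},\qquad \hat\pi_n(z)=\int\frac{\pi_n(t)w(t)}{z-t}\,dt .
\]
For $n=0$ the second row is $(0,1)$ and $h_{-1}=\infty$. This is the unique solution of the Fokas-Its-Kitaev problem \cite{FIK}: $Y_+=Y_-\sm{1&-iw\\0&1}$ and $Y=(I+\O(1/z))z^{n\sigma_3}$ at infinity.

\begin{definition}
Let $\mu_V$ be the equilibrium measure of $V$ on $J$, and $\rho$ its density. The \emph{phase} of $V$ is
\[
\varphi=\tfrac N2(V+l)-g,\qquad g(z)=N\int\log(z-t)\,d\mu_V(t).
\]
Here $l$ is the Lagrange multiplier, so that $\Re\varphi\ge0$ on $J$ with equality on $\supp\mu_V$. By Lemma \ref{eqm}, $q=(z^2-1)(\varphi'/N)^2$ is holomorphic in $D$ and has at most $m=m(\mathcal B)$ zeros near $J$. Let $\Z$ consist of $\pm1$ and the zeros of $q$.

A \emph{system of centers} with parameters $(\e,\delta)$ is a set of at most $m+2$ points $x_j\in J$, including $\pm1$, with two properties: the points are at least $\sqrt\delta$ apart, and every point of $\Z$ at distance less than $\sqrt\delta$ from $J$ lies within $\e$ of some $x_j$. An interval between consecutive centers is a \emph{band} if its midpoint lies in $\supp\mu_V$, and a \emph{void} otherwise.
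\end{definition}

Nothing is assumed about the zeros inside a cluster. They may form several small cuts and gaps on unrelated scales. The Airy function is accordingly replaced by the following special functions, each of which depends on finitely many parameters.

\begin{definition}\label{models}
Let $\J$ be $\R$, $(-\infty,0]$ or $[0,\infty)$. A \emph{local phase} is a real holomorphic function $\theta$ on $\C\setminus\R$, with continuous boundary values, such that:
\begin{itemize}
\item $p=(\theta')^2$ is a nonzero polynomial, divided by $\z$ if $\J\ne\R$;
\item $\mu_\theta=\pi^{-1}d\Im\theta_+$ is a nonnegative measure on $\J$, and $\Re\theta=0$ on its support.
\end{itemize}
It is \emph{active} if $\Re\theta\ge0$ on $\J$, and \emph{passive} otherwise. Let $\beta$ be the constant value of $\Im\theta_+$ on a ray disjoint from $\supp\mu_\theta$, taking the right ray if there is a choice. Active phases are of three types.
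\begin{enumerate}[(a)]
\item \emph{Bulk}: the support is unbounded on both sides. Set $B=e^{\mp i\pi\sigma_1/4}$.
\item \emph{Edge}: it is unbounded only to the left, or only to the right. Set $B=\z^{-\sigma_1/4}e^{\pm i\beta\sigma_3}$ or $B=(-\z)^{\sigma_1/4}e^{\pm i\beta\sigma_3}$, respectively.
\item \emph{Island}: it is compact, with mass $\nu\ge0$. Then $W=2\big(\theta\mp i\beta+\int\log(\z-t)\,d\mu_\theta(t)\big)$ is a real polynomial. For the weight $e^{-W}$ on $\J$ let $n$ be the least index with $h_n\le1$. Set $\Psi_\theta=Y_n[e^{-W}]e^{-W\sigma_3/2}$ and
\[
B=\mat{1&0\\ \frac{2\pi}{h_{n-1}\z}&1}\mat{1&\frac{h_n}{2\pi\z}\\0&1}\z^{(n-\nu)\sigma_3}e^{\pm i\beta\sigma_3}.
\]
\end{enumerate}
In cases (a) and (b), $\Psi_\theta$ is the function with the standard jump on $\J$ and an expansion
\begin{equation}\label{asy}
\Psi_\theta\,L\,e^{\theta\sigma_3}\sim(I+A_1\z^{-1}+A_2\z^{-2}+\cdots)B,\qquad\z\to\infty .
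\end{equation}
Here $L=\sm{1&0\\ \mp i&1}$ in thin sectors along the rays of the support, and $L=I$ elsewhere. In case (c) the $A_i$ are also defined by \eqref{asy}.

The passive phases that occur have $\mu_\theta=0$. For them set $A_i=0$, $B=e^{\pm i\beta\sigma_3}$ and $\Psi_\theta=e^{-(\theta\mp i\beta)\sigma_3}\sm{1&-b\\0&1}$, where $b$ equals $\pm\frac i2$, $\frac1{2\pi}\log\z$ or $-\frac1{2\pi}\log(-\z)$ for the three choices of $\J$.
\end{definition}

\begin{definition}\label{param}
Fix a system of centers and an integer $r\ge0$. On $D_j=\{|z-x_j|<4\delta\}$, Lemma \ref{normal} gives $\varphi=\theta_j\circ f_j$ with a conformal map $f_j$ and a local phase $\theta_j$. Let $\Psi_j,B_j$ be the corresponding matrices composed with $f_j$, and let $A_{j,i}$ be the coefficients.

Let $M$ be holomorphic on $\C\setminus J$ with $M(\infty)=I$, such that $E_j=MB_j^{-1}$ is holomorphic in $D_j$ and
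\[
M_+=M_-(-i\sigma_1)\ \text{ on bands},\qquad M_+=M_-e^{2i\beta\sigma_3}\ \text{ on voids},
\]
with $\beta$ the value of $\Im\varphi_+$ at the midpoint of the void.

Put $\Delta=E_j\big(\sum_{1\le i\le r}A_{j,i}f_j^{-i}\big)E_j^{-1}$ in $D_j$. Write $[F]_-$ for the sum of the principal parts of $F$ at all centers, and $[F]_+=F-[F]_-$. Set $G_0=I$ and $G_{i+1}=I-[G_i\Delta]_+$. Let $R_{\rm in}$ and $R_{\rm out}$ be $G_r$ and $I+[G_r\Delta]_-$, each divided by the square root of its determinant. Finally,
\[
\sqrt{2\pi}\,k(x)=\begin{cases}
R_{\rm in}E_j\Psi_je_1,& |x-x_j|\le3\delta,\\
2R_{\rm out}\Re(e^{-\varphi_+}M_+e_1),& x\text{ in a band},\ \min_j|x-x_j|\ge2\delta,\\
R_{\rm out}\,e^{-\varphi_+}M_+e_1,& x\text{ in a void},\ \min_j|x-x_j|\ge2\delta .
\end{cases}
\]
Where two lines apply, either may be used, provided the same one is used for $x$ and $y$ whenever $|x-y|<\delta/2$.
\end{definition}

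\begin{theorem}\label{main}
Assume \textup{(GA)}. There are $\gamma\ge1$ and $c>0$, and for every $r\ge0$ a number $\delta_0>0$, with the following properties.
\begin{enumerate}[(a)]
\item For every $V\in\mathcal B$ and every system of centers with
\begin{equation}\label{range}
N^{-1/(m+2)}\le\e\le\delta^\gamma,\qquad\delta\le\delta_0,
\end{equation}
the objects in Definition \ref{param} exist, and for all $x,y\in J$
\begin{equation}\label{new}
K_{N,V}(x,y)=\frac{k_1(x)k_2(y)-k_2(x)k_1(y)}{x-y}+k(y)^T\O\big(\e^{(r+1)/4}\big)\,k(x).
\end{equation}
The error bound depends only on $D$, $\mathcal B$ and $r$.
\item For $N\ge N_0(\mathcal B,r)$, every $V\in\mathcal B$ has such a system with $\e\le N^{-c}$. Hence, given $a>0$, a fixed $r$ makes the error matrix $\O(N^{-a})$ uniformly on $\mathcal B$.
\item Let $V|_J$ be extended continuously to a larger, possibly unbounded, closed interval $\hat J$, with $\Re\varphi(x)\ge c_1N\log(2+|x|)$ on $\hat J\setminus J$ for some $c_1>0$. Then \eqref{new} holds for the kernel of $\hat J$ and all $x,y\in\hat J$. Here $\hat J\setminus J$ counts as a void, and the constants also depend on $c_1$.
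\end{enumerate}
\end{theorem}

\begin{remark}
(a) The theorem contains \eqref{old}. In the setting of \cite{KSSV}, take $\delta$ fixed and use as centers the passive points $\pm1$ and the edges $a_V,b_V$. Then $M=\big(\frac{z-a_V}{z-b_V}\big)^{\sigma_1/4}$, both edge models are the Airy model, and $A_{j,i}=\O(1/N)$. Thus $R_{\rm in},R_{\rm out}=I+\O(1/N)$. Dropping them gives the $k$ of \cite{KSSV}, up to their rescaling and a rotation by $\pi/4$. Part (c) covers their unbounded intervals and removes the restriction to bounded $x,y$.

(b) Without islands, $M$ is the theta function parametrix of \cite{DKMVZ} for the union of the bands. Islands multiply it by a Szeg\H{o} function and a rational matrix. The corrections $R_{\rm in},R_{\rm out}$ require only finitely many residues and equal $I$ for $r=0$. The exponents $c$ and $1/4$ are far from optimal.

(c) For bulk and edge phases put
\[
K_\theta(u,v)=\frac{\det(\Psi_\theta(u)e_1,\Psi_\theta(v)e_1)}{2\pi(u-v)}.
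\]
Only the growing terms of $\theta$ matter here, because the others change $\Psi_\theta$ by a constant left factor. Up to reflection, these terms are $\pm iP(\z)$ or $\z^{1/2}P(\z)$ with a real polynomial $P$. The lowest degrees give the sine, Airy and Bessel kernels. The higher ones give the kernels of Painlev\'e I and II type, as in \cite{BI,CV,CIK,DDL}. In Theorem \ref{main} their parameters may be unbounded.
\end{remark}

\begin{theorem}\label{bulk}
Assume \textup{(GA)}. If $x\in J\setminus\Z$, $\rho(x)>0$ and $|y-x|\le c\dist(x,\Z)$, then
\[
\left|K_{N,V}(x,y)-\frac{\sin\big(\pi N\int_y^x\rho\big)}{\pi(x-y)}\right|\le\frac C{\dist(x,\Z)}.
\]
\end{theorem}

This order is attained already for convex $V$, by the oscillating term in \cite[Theorem 1.5(i)]{KSSV}.

\begin{theorem}\label{class}
Let $V_N\in\mathcal B$, $x_N\in J$ and $\ell_N\downarrow0$. Suppose that along a subsequence $(J-x_N)/\ell_N$ tends to $\J$, and that
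\[
\ell_NK_{N,V_N}(x_N+\ell_Nu,x_N+\ell_Nv)\to K(u,v)\not\equiv0
\]
locally uniformly in the interior of $\J^2$. Then, after a translation, either $K=K_\theta$ for a phase of bulk or edge type, or
\[
K(u,v)=\Big(\sum_{j<n}p_j(u)p_j(v)+t\,p_n(u)p_n(v)\Big)e^{-(W(u)+W(v))/2},\qquad0<t\le1 .
\]
Here $W$ is a real polynomial and the $p_j$ are orthonormal for $e^{-W}$ on $\J$.
\end{theorem}

The proofs use the transformations of the Deift-Zhou method \cite{DZ,DKMVZ} in an unusual order. We first bound the exact solution, and then deduce the existence and size of the parametrices from this bound. Several tools are borrowed. The bound combines Totik's discretization of potentials \cite{T} with the Szeg\H{o}-Widom use of harmonic measure \cite{W}. The normal form is the versal deformation of a quadratic differential, cf.\ \cite{HM}. Smooth cut-offs replace contours as in \cite{MM}. The island parametrix with its pole correction goes back to \cite{BL,Cl,Mo}, and interpolating kernels with $t<1$ appear in \cite{Cl}.

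Section \ref{s2} studies the phase. Section \ref{s3} contains the a priori bound and the comparison with the parametrix. The three theorems are proved in Section \ref{s4}. The uniform estimates for the local models are proved in the Appendix.

\section{The equilibrium measure and its phase}\label{s2}

We call a measure $\mu$ \emph{$\Gamma$-doubling} if for all intervals $I'\subset I\subset\supp\mu$
\begin{equation}\label{dbl}
\Gamma^{-1}(|I'|/|I|)^\Gamma\le\mu(I')/\mu(I)\le\Gamma(|I'|/|I|)^{1/\Gamma}.
\end{equation}

\begin{lemma}\label{eqm}
The function $q$ is holomorphic in $D$, and $\rho=\pi^{-1}\sqrt{\max(q,0)/(1-x^2)}$. There are $m$ and $d_0>0$ such that, within distance $d_0$ of $J$, $q=Pu$ with $c\le|u|\le C$, $|u'|\le C$, and $P$ monic of degree at most $m$ with bounded zeros. The measure $\mu_V$ is $C$-doubling, its support consists of at most $m+1$ intervals, and $\rho\ge c$ on an interval of length $c$.
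\end{lemma}

\begin{proof}
As in \cite{DKM}, move $\mu_V$ along the real and imaginary parts of the vector field $h(t)=(t^2-1)/(z-t)$, which vanishes at $\pm1$. Minimality of the energy gives $\iint\frac{h(t)-h(s)}{t-s}\,d\mu_Vd\mu_V=\int V'h\,d\mu_V$, that is,
\[
q(z)=1+\tfrac14(z^2-1)V'(z)^2-\int\frac{(z^2-1)V'(z)-(t^2-1)V'(t)}{z-t}\,d\mu_V(t).
\]
So $q$ is holomorphic and locally bounded in $D$, uniformly on $\mathcal B$. Stieltjes inversion gives $\rho$. Since $\mu_V$ has mass one, $\max_Jq\ge1$. This gives the interval on which $\rho\ge c$. The factorization follows from the theorems of Montel and Hurwitz.

By Markov's inequality, $|P|\ge\frac12\max_I|P|$ on a fixed proportion of any interval $I$. For $I\subset\supp\mu_V$, therefore, $\mu_V(I)$ is comparable to $\max_I|P|^{1/2}\int_I(1-x^2)^{-1/2}dx$. Now \eqref{dbl} follows from its validity for the arcsine measure and from Chebyshev's inequality $\max_I|P|\le(4|I|/|I'|)^m\max_{I'}|P|$.
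\end{proof}

The last argument also shows that $\mu_\theta$ is doubling, with a constant that depends only on the degree of $p$. All local phases below have at most $m$ zeros. The next two lemmas and \eqref{E}--\eqref{jumps} apply equally to active local phases, with $\J$ in place of $J$ and with $\Z$ consisting of $0$ and the zeros of $p$.

\begin{lemma}\label{sign}
There is $c_0>0$ such that for $x\in J$, $d=\dist(x,\Z)$ and $|z-x|\le c_0d$,
\begin{align*}
\Re\varphi(z)&\le-\tfrac12|\varphi'(x)|\,|\Im z|&&\text{if }x\in\supp\mu_V,\\
\Re\varphi(z)&\ge\tfrac12c_0d\,|\varphi'(x)|&&\text{otherwise}.
\end{align*}
\end{lemma}

\begin{proof}
For small $c_0$, the continuation of $\varphi'_+$ differs from $\varphi_+'(x)$ by at most $\frac1{10}|\varphi'(x)|$ on $|z-x|\le2c_0d$. In the first case $\Re\varphi=0$ and $\varphi'_+=i\pi N\rho$ on the axis, and we integrate vertically. In the second case $\varphi'$ is real on the axis and $\Re\varphi(x\pm2c_0d)\ge0$. Hence $\Re\varphi(x)\ge1.8\,c_0d|\varphi'(x)|$, and passing to $z$ costs at most $1.1\,c_0d|\varphi'(x)|$.
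\end{proof}

Let $\chi$ be a cut-off function that is even in $\Im z$, equals $1$ near the axis, and is supported in the discs of Lemma \ref{sign}. Away from $\Z$ define
\begin{equation}\label{E}
\E=\mat{1&0\\ \mp i\chi e^{2\varphi}&1}\ \text{along }\supp\mu_V,\qquad
\E=\mat{1&\pm\frac i2\chi e^{-2\varphi}\\0&1}\ \text{along the rest of }J,
\end{equation}
and $\E=I$ elsewhere. By Lemma \ref{sign}, $\E^{\pm1}$ is bounded, and the off-diagonal entry is exponentially small where $\chi\neq1$. If $\Psi$ has the standard jump on $J$, direct multiplication shows that $S=\Psi e^{\varphi\sigma_3}\E$ satisfies
\begin{equation}\label{jumps}
S_+=S_-(-i\sigma_1)\ \text{ on }\supp\mu_V,\qquad S_+=S_-e^{2i\Im\varphi_+\sigma_3}\ \text{ on }\R\setminus\supp\mu_V .
\end{equation}

\begin{lemma}\label{axis}
Let $x\in\R$ and suppose that $|F(z)|\le A(\ell/|\Im z|)^a$ for $|z-x|<\ell$. Assume either that $F$ is holomorphic in this disc, or that $F=\Psi e^{\varphi\sigma_3}$ with $\Psi$ as above and $\ell\le c_0\dist(x,\Z)$. Then $|F|\le C_aA$ for $|z-x|\le\ell/2$.
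\end{lemma}

\begin{proof}
In the first case $\log|F|$ is subharmonic, and $\log|\Im z|$ is locally integrable. In the second case take $\chi=1$. Then $F\E$ has a constant unitary jump by \eqref{jumps}, and the first case applies once this jump is removed.
\end{proof}

\begin{lemma}\label{normal}
Assume \eqref{range} with $\delta_0$ small. On $|z-x_j|<c\sqrt\delta$ we have $\varphi=\theta_j\circ f_j$, where $f_j$ is real, $f_j(x_j)=0$, $|f_j'-1|\le\frac12$, and $\theta_j$ is a local phase, with $\J\neq\R$ exactly when $x_j=\pm1$. The zeros of $(\theta_j')^2$ lie in $|\z|\le2\e$, and $\e|\theta_j'|\ge c\sqrt N$ on $|\z|=4\e$. If $\theta_j$ is passive, then $\Re\varphi\ge c\sqrt N$ on $D_j$ and $\mu_{\theta_j}=0$.
\end{lemma}

\begin{proof}
Let $s=1$ if $x_j=\pm1$ and $s=0$ otherwise. Let $n$ be the number of zeros of $q$ within $\e$ of $x_j$. Put $z=x_j+c\sqrt\delta\,t$, and let $\mathcal A$ be the Banach algebra of real power series in $t$ with summable coefficients. By Lemma \ref{eqm}, a constant multiple of $t^s(\varphi')^2$ is as close to $t^n$ in $\mathcal A$ as we wish, if first $c$ and then $\delta_0$ are small.

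Consider the smooth map $(P,f)\mapsto P(f)(f')^2(t/f)^s$, where $P$ is real and monic of degree $n$, $f(0)=0$, and $f'\in\mathcal A$ is close to $1$. Its derivative at $(t^n,t)$ is
\[
\Big(\dot P,\sum_{i\ge1}a_it^i\Big)\mapsto\dot P+\sum_{i\ge1}(n-s+2i)a_it^{n+i-1},
\]
an isomorphism onto $\mathcal A$. The inverse function theorem yields, after scaling back, $(\varphi')^2=p(f_j)(f_j')^2$. The zeros of $\z^sp$ are the images of the $n$ zeros of $q$. Since there are no others, $\theta_j=\varphi\circ f_j^{-1}$ continues to both half-planes and is a local phase. On $|\z|=4\e$ we have $\e|\theta_j'|\ge cN\e^{1+m/2}\ge c\sqrt N$.

For $|\z|\ge4\e$, $|\theta_j'|$ is comparable to $\lambda|\z|^{a-1}$ with some $\lambda>0$ and $a=1+(n-s)/2\ge\frac12$. If $\theta_j$ is passive, $\Re\theta_j$ decreases along a ray of $\J$. It is still nonnegative at distance $c\sqrt\delta/2$, so it is at least $c'\lambda\delta^{a/2}$ at distance $\delta$. Its oscillation on $f_j(D_j)$ is only $\O(\lambda\delta^a)$, and $\lambda\e^a\ge c\sqrt N$. This proves the last claim.
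\end{proof}

\section{The Riemann-Hilbert problem: a priori bounds and parametrix}\label{s3}

The first three results concern a general compactly supported measure $\mu$, with $g=\int\log(z-t)\,d\mu(t)$ and $U=\Re g$. Their constants depend only on $\Gamma$. We say that $\mu$ satisfies \textbf{(H)} if:
\begin{itemize}
\item it is $\Gamma$-doubling and has integer mass $n$;
\item its support is a union of at most $\Gamma$ non-overlapping intervals $\Sigma_i$;
\item $\Sigma_1\subset[-\Gamma,\Gamma]$, $|\Sigma_1|\ge1/\Gamma$ and $\mu(\Sigma_1)\ge\Gamma$.
\end{itemize}
The other intervals may be arbitrarily short, long or distant.

\begin{lemma}\label{discr}
Under \textup{(H)} there is a polynomial $P$ of degree $n$ with $|P|e^{-U}\le C$ on $\C$, and $|P(z)|e^{-U(z)}\ge c\,d^C$ for $|z|\le2\Gamma$, where $d=\min(1,\dist(z,\supp\mu))$.
\end{lemma}

\begin{proof}
The upper bound in \eqref{dbl} implies, for intervals $I\subset\supp\mu$ and all $z$,
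\begin{equation}\label{avg}
\frac1{\mu(I)}\int_I\log|z-t|\,d\mu(t)=\log\max_{t\in I}|z-t|+\O(1).
\end{equation}
Let $\nu_i=\mu(\Sigma_i)$, and let $U_i$ be the left side of \eqref{avg} for $I=\Sigma_i$. Put $n_i=\lceil\nu_i\rceil$ for $i\ge2$, and $n_1=n-\sum_{i\ge2}n_i\ge1$. Cut $\Sigma_i$ into $n_i$ consecutive intervals $I_k$ of equal mass, with centers of mass $t_k$, and set $P_i=\prod_k(z-t_k)$. Then
\[
\log|P_i(z)|-n_iU_i(z)=\sum_kb_k,\qquad b_k=\frac1{\mu(I_k)}\int_{I_k}\log\frac{|z-t_k|}{|z-t|}\,d\mu(t).
\]

Let $x\in I_{k_0}$ be the point of $\Sigma_i$ nearest to $z$, and $d_k=\dist(x,I_k)$. Taylor's formula gives $|b_k|\le|I_k|^2/d_k^2$. Consider a block $2^j\le\pm(k-k_0)<2^{j+1}$ with $j\ge1$, and let $H$ be the interval from $x$ to the far end of the block. For $k$ in the block, \eqref{dbl} gives $d_k\ge c|H|$ and $|I_k|\le C2^{-j/\Gamma}|H|$. The block therefore contributes at most $C2^{-j/\Gamma}$, which is summable.

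The at most three remaining terms equal $\log\min(1,|z-t_k|/|I_k|)+\O(1)$ by \eqref{avg}. They are bounded above. For $|z|\le2\Gamma$ they are at least $\log d-C$. This is clear for bounded $|I_k|$. A long $I_k$ does not overlap $\Sigma_1$, and by \eqref{dbl} $t_k$ has distance at least $c|I_k|$ from its ends, so that $|z-t_k|\ge c|I_k|-3\Gamma$.

Finally, $\sum n_iU_i-U=\sum_{i\ge2}(n_i-\nu_i)(U_i-U_1)$. Put $a_i=\log(1+\max_{\Sigma_i}|t|)$. By \eqref{avg}, $U_i-U_1-a_i$ is at most $C$ on $\C$, and at least $\log d-C$ for $|z|\le2\Gamma$. A constant multiple of $\prod P_i$ has the required properties.
\end{proof}

\begin{lemma}\label{jensen}
Let $U$ be continuous. Let $\Sigma\supset\supp\mu$ be a union of at most $\Gamma$ compact intervals that contains an interval $I\subset[-\Gamma,\Gamma]$ of length $\lambda\le1$. If $\deg P\le\mu(\R)+\Gamma$ and $d=\min(1,\dist(z,\Sigma))$, then
\[
|P(z)|^2e^{-2U(z)}\le C\Big(\frac{1+|z|}{\lambda d}\Big)^C\int_\Sigma|P|^2e^{-2U}dx .
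\]
\end{lemma}

\begin{proof}
Let $G\le G_I$ be the Green functions of the complements of $\Sigma$ and $I$ with pole at infinity. Then $\log(1+|z|)-C\le G_I(z)\le\log\frac{1+|z|}\lambda+C$. Let $\omega(x)\,dx$ be harmonic measure on $\Sigma$ seen from $z$, and put $u=2\log|P|-2U$. The function $u-2\Gamma G$ is subharmonic and bounded above off $\Sigma$. With Jensen's inequality,
\[
u(z)\le2\Gamma G(z)+\int u\,\omega\le2\Gamma G_I(z)+\log\int_\Sigma e^u+\int\omega\log\omega .
\]
On a component $[a,b]$ of $\Sigma$, $\omega$ is dominated by the harmonic measure of $[a,b]$ alone:
\[
\omega(x)\le\frac1{\pi|z-x|}\left|\frac{(z-a)(z-b)}{(x-a)(x-b)}\right|^{1/2}.
\]
For any endpoint $a$ of $\Sigma$ and all $x\in\Sigma$,
\[
\log^+\frac{|z-a|}{|x-a|}\le\log\frac{|z-a|}{|x-a|}+\log\frac{2(1+|z|)}d+G_I(x)+C .
\]
The first term has $\omega$-integral at most $G(z)$, because $\log|\cdot-a|-G$ is harmonic and bounded above off $\Sigma$. Also $\int G_I\,\omega\le G_I(z)$. Summing over the endpoints gives $\int\omega\log\omega\le C(1+G_I(z)+\log\frac1d)$.
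\end{proof}

\begin{proposition}\label{apriori}
Assume \textup{(H)}. Let $w$ have compact support and satisfy $0\le w\le e^{-2U}$, with $w=e^{-2U}$ on $\supp\mu$. Put $T=Y_n[w]e^{-g\sigma_3}$ and $d(z)=\min(1,\dist(z,\supp w))$. Then
\[
|T(z')^{-1}T(z)|\le C\big(d(z)d(z')\big)^{-C},\qquad|z|,|z'|\le2\Gamma .
\]
If $\supp w\subset[-\Gamma,\Gamma]$, then also $|T(z)|\le Cd(z)^{-C}$ for all $z$.
\end{proposition}

\begin{proof}
Let $\Pi$ be the orthogonal projection in $L^2(w)$ onto polynomials of degree less than $n$, and $\mathcal K$ its kernel. Let $c_z(t)=1/(z-t)$ and $u_z=c_z-\Pi c_z$, a rational function. The Christoffel-Darboux formula gives
\[
Y_n(z')^{-1}Y_n(z)=(z'-z)\mat{u_{z'}(z)&\frac1{2\pi}\int u_zu_{z'}w\\ 2\pi\mathcal K(z,z')&-u_z(z')}.
\]
Lemma \ref{jensen} yields $\mathcal K(z,\bar z)\le Cd(z)^{-C}e^{2U(z)}$. With $P$ from Lemma \ref{discr}, put $\tilde c_z=c_zP/P(z)$. As $\tilde c_z-c_z$ is a polynomial of degree less than $n$, we have $u_z=\tilde c_z-\Pi\tilde c_z$. Hence
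\[
\|u_z\|\le\|\tilde c_z\|\le Cd(z)^{-C}e^{-U(z)},\qquad
|u_{z'}(z)|\le\frac{|P(z)|}{|z-z'||P(z')|}+\mathcal K(z,\bar z)^{1/2}\|\tilde c_{z'}\|.
\]
These estimates bound all four entries. For the last claim, average over $|z'|=2\Gamma$ using $T(\infty)=I$, and apply the maximum principle for $|z|>2\Gamma$.
\end{proof}

We return to $V$ and assume \eqref{range}. Take $\mu=N\mu_V$ and $w=e^{-N(V+l)}=e^{-2U-2\Re\varphi}$ on $J$. Then (H) holds by Lemma \ref{eqm}. The function $\Psi=Te^{-\varphi\sigma_3}$ has the standard jump on $J$, and
\begin{equation}\label{CD}
K_{N,V}(x,y)=\frac{\det(\Psi(x)e_1,\Psi(y)e_1)}{2\pi(x-y)}.
\end{equation}

Let $\Omega=\{z:\min_j|z-x_j|>\delta\}$. Proposition \ref{apriori} and Lemma \ref{axis} give $|T|\le\delta^{-C}$ on $\Omega$. Define $\E$ on $\Omega$ with a cut-off that falls from $1$ to $0$ as $|\Im z|$ goes from $c\delta$ to $2c\delta$, and let $S=T\E$. Since $N\delta^{1+m/2}\ge\sqrt N$, Lemma \ref{sign} gives $\db\E=\O(e^{-c\sqrt N})$.

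We use the following standard fact, obtained from the Neumann series for the solid Cauchy transform and from Liouville's theorem:
\begin{equation}\label{small}
\begin{gathered}
\text{if $\|\mathcal W\|_{L^1(\C)}+\|\mathcal W\|_{L^\infty(\C)}\le\tau$ is small, then $\db X=X\mathcal W$, $X(\infty)=I$}\\
\text{has exactly one continuous solution, and $X=I+\O(\tau)$.}
\end{gathered}
\end{equation}

\begin{theorem}\label{compare}
For large $\gamma$ and small $\delta_0$, the matrix $M$ exists and is unique, and $|M|\le\delta^{-C}$ on $\Omega$, $|E_j|\le\delta^{-C}$ on $D_j$. The matrices
\[
Q_0=SM^{-1}R_{\rm out}^{-1}\ \text{ on }\Omega,\qquad Q_j=\Psi\Psi_j^{-1}E_j^{-1}R_{\rm in}^{-1}\ \text{ on }D_j
\]
have determinant one and equal $I+\O(\delta\e^{(r+1)/4})$. Each $Q_j$ is holomorphic, and $Q_0$ is holomorphic where $|\Im z|<c\delta$.
\end{theorem}

\begin{proof}
In this proof the exponents $C$ do not depend on $r$. Put $\kappa=(2\e)^{1/3}$. On the annulus $D_j\cap\Omega$ the matrix $P_j=\Psi_je^{\varphi\sigma_3}\E B_j^{-1}$ has no jump, $\db P_j=\O(e^{-c\sqrt N})$, and
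\begin{equation}\label{match}
P_j=I+\sum_{1\le i\le r}A_{j,i}f_j^{-i}+\O\big((\kappa/\delta)^{r+1}\big),\qquad A_{j,i}=\O(\kappa^i),\qquad|B_j|\le\delta^{-C}.
\end{equation}
For passive centers this follows from Lemma \ref{normal}. For active centers it is Proposition \ref{model}; the different cut-off used there changes $\E$ only by $\O(e^{-c\sqrt N})$. The matrix $H_j=\Psi\Psi_j^{-1}$ is holomorphic in $D_j$, and $S=H_jP_jB_j$ on the annulus. The maximum principle gives $|H_j|\le\delta^{-C}$ on $D_j$.

\emph{Construction of $M$.} Let $\chi_j$ be a cut-off equal to $1$ for $|z-x_j|\le2\delta$ and to $0$ for $|z-x_j|\ge3\delta$. Put
\[
\tilde M=H_j\big(\chi_jI+(1-\chi_j)P_j\big)B_j\ \text{ in }D_j,\qquad\tilde M=S\ \text{ elsewhere}.
\]
By \eqref{jumps}, $\tilde M$ has the jumps, singularities and normalization required of $M$. Moreover $\mathcal W=-(\db\tilde M)\tilde M^{-1}$ is $\O(\kappa\delta^{-C})$ and has bounded support. For large $\gamma$, \eqref{small} applies, and $M=X\tilde M$ is a solution with the stated bounds. By Liouville's theorem it is unique and real, and $\det M=1$.

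\emph{Comparison.} On the annuli $\Delta=\O(\kappa\delta^{-C})$, and $[\,\cdot\,]_\pm$ are bounded in the sup-norm over the annuli. Hence, with $\tau=(\kappa\delta^{-C})^{r+1}$,
\[
G_r(I+\Delta)-\big(I+[G_r\Delta]_-\big)=G_r-G_{r+1}=\O(\tau).
\]
By \eqref{match}, $E_jP_jE_j^{-1}=I+\Delta+\O(\tau)$, and this matrix has determinant one. The relation therefore survives the normalization of determinants, and
\[
Q_j^{-1}Q_0=R_{\rm in}E_jP_jE_j^{-1}R_{\rm out}^{-1}=I+\O(\tau)\qquad\text{on }D_j\cap\Omega .
\]
The jumps of $S$ and $M$ cancel in $Q_0$. Also $\db Q_0=Q_0\,\O(e^{-c\sqrt N})$, and $\db Q_0=0$ for $|\Im z|<c\delta$. Let $Q=\chi_jQ_j+(1-\chi_j)Q_0$ in $D_j$ and $Q=Q_0$ elsewhere. Then $Q(\infty)=I$ and $\db Q=Q\,\O(\tau/\delta)$, with bounded support. By \eqref{small}, $Q$, and hence each of $Q_0,Q_j$, is $I+\O(\tau/\delta)$. For $\gamma$ large, independently of $r$, we have $\tau/\delta^2=\O(\e^{(r+1)/4})$.
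\end{proof}

\section{Proofs of the main results}\label{s4}

\begin{proof}[Proof of Theorem \ref{main}]
(a) Near $x_j$ we have $\Psi e_1=\sqrt{2\pi}\,Q_jk$. On $\Omega$ we have $\Psi e_1=Q_0R_{\rm out}M\E^{-1}e^{-\varphi\sigma_3}e_1$. On the axis this equals $\sqrt{2\pi}\,Q_0k$, by \eqref{E} and because $iM_+e_2=M_-e_1$ on bands.

Write $Q(x)$ for the matrix that belongs to the line chosen for $k(x)$. Theorem \ref{compare} gives
\[
Q(y)^{-1}Q(x)=I+\O\big(|x-y|\e^{(r+1)/4}\big).
\]
This is immediate for $|x-y|\ge\delta/2$ and follows from Cauchy's estimate otherwise. Since $\det Q=1$, \eqref{CD} becomes $\det\big(Q(y)^{-1}Q(x)k(x),k(y)\big)/(x-y)$, which is \eqref{new}.

(b) For each $z\in\Z$ within $d_0$ of $J$, let $\hat z$ be the nearest point of $J$. There are at most $s=(m+2)^2$ numbers of the form $|z-\hat z|$ or $|\hat z-\hat z'|$. Define $t_0,\dots,t_s$ by $t_{i+1}=t_i^{4\gamma}$ and $t_s^\gamma=N^{-1/(m+2)}$. For large $N$ the $s+1$ intervals $[t_i^\gamma/2,\sqrt{t_i})$ are disjoint, so one of them contains none of these numbers.

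Take the corresponding $\delta=t_i$ and $\e=\delta^\gamma\le t_0^\gamma=N^{-c}$. Then $|\hat z-\hat z'|<\sqrt\delta$ is an equivalence relation, with classes of diameter less than $\e/2$. Representatives of the classes, chosen to include $\pm1$, form a system of centers.

(c) Let $K$ be the kernel built from the polynomials of $J$ and the extended $V$, and let $\hat K$ be the kernel of $\hat J$. At an endpoint adjacent to $\hat J\setminus J$, the local phase is passive or is an island with $\nu=n=0$. Near such an endpoint and on $\hat J\setminus J$, $k$ is thus $e^{-\varphi}$ times a holomorphic vector whose norm lies between $\delta^C$ and $\delta^{-C}$. Here $e^{-\varphi}$ is formed with the extended $V$.

The proof of (a) gives \eqref{new} for $K$ on $\hat J^2$. It follows that $|K(x,t)|\le\delta^{-C}|k(x)|e^{-\Re\varphi(t)}$ for $x\in\hat J$ and $t\in\hat J\setminus J$. If $A\ge0$ is the Gram matrix of the $p_j$ over $\hat J\setminus J$, then $\hat K$ has coefficient matrix $(I+A)^{-1}$, and $0\le I-(I+A)^{-1}\le A$. Therefore
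\[
|K-\hat K|(x,y)\le\|K(x,\cdot)\|_{L^2(\hat J\setminus J)}\|K(y,\cdot)\|_{L^2(\hat J\setminus J)}\le Ce^{-cN}|k(x)||k(y)|.\qedhere
\]
\end{proof}

For the other two theorems we need one more bound. Let $I\subset J$ be an interval with midpoint $x$ and length $\ell$. Rescale $I$ to unit length and apply Lemma \ref{jensen} with $\Sigma=I\cup\supp\mu_V$. For $z$ near $J$ this gives
\begin{equation}\label{Kbound}
K_{N,V}(z,\bar z)\le\frac C\ell\Big(\frac{\ell+|z-x|}{\min(\ell,|\Im z|)}\Big)^C\exp\Big(2\max_I\Re\varphi-2\Re\varphi(z)\Big).
\end{equation}
The left side is the squared norm of a holomorphic vector, so Lemma \ref{axis} applies to it.

\begin{proof}[Proof of Theorem \ref{bulk}]
Put $\ell=c_0\dist(x,\Z)$ and $\Sigma_1=[x-\ell,x+\ell]$, and fix a large $\Gamma$. Suppose first that $N\mu_V(\Sigma_1)<\Gamma$. Then $\Re\varphi$ is bounded on $|z-x|\le\ell$, so $K_{N,V}(x,y)=\O(1/\ell)$ by \eqref{Kbound}. The sine term is also $\O(1/\ell)$.

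Otherwise (H) holds after rescaling $\Sigma_1$ to $[-1,1]$. Continue $S=T\E$, with $\chi=1$, from the upper half of the disc to the whole disc. By Proposition \ref{apriori} and Lemma \ref{axis}, $S(x+i\ell/2)^{-1}S(z)$ is bounded for $|z-x|\le\ell/2$. It has determinant one, so $S(y)^{-1}S(x)=I+\O(|x-y|/\ell)$ for $|y-x|\le\ell/4$. Now insert $\Psi e_1=S\,(e^{-\varphi_+},ie^{\varphi_+})^T$ into \eqref{CD}, and use $\varphi_+(x)-\varphi_+(y)=i\pi N\int_y^x\rho$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{class}]
If $\J$ is a half-line, we translate so that $x_N=\pm1$. Let $K_N,\Psi_N,T_N,\varphi_N$ denote the rescaled objects in the variable $\z=(z-x_N)/\ell_N$. We pass to subsequences freely. By Lemma \ref{eqm}, $(\varphi_N')^2=\Lambda_N^2p_N$ with $\Lambda_N>0$ and $p_N\to p$. Here $p$ is a nonzero polynomial, divided by $\z$ if $\J\ne\R$.

\emph{The scale.} Suppose that $\Lambda_N\to0$. Then $\Re\varphi_N$ has bounded oscillation on discs whose radii tend to infinity, and \eqref{Kbound} gives $K=0$.

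Suppose that $\Lambda_N\to\infty$, and let $u$ be interior to $\J$. If $p(u)<0$, Theorem \ref{bulk} gives $K_N(u,u)\to\infty$, which is excluded. If $p(u)>0$, choose a short interval $I$ near $u$, on the side where $\Re\varphi_N$ is smaller. The exponent in \eqref{Kbound} is then at most $-c\Lambda_N$ on a small disc around $u$. So $K(u,u)=0$, and again $K=0$.

We may therefore assume that $\Lambda_N=1$ and that $\varphi_N-\varphi_N(\pm i0)$ converges to a function $\theta$, locally uniformly up to the axis.

\emph{Unbounded support.} Suppose that $\mu_\theta$ has unbounded support. Since $\Re\varphi_N$ vanishes where $p_N<0$, the numbers $\Re\varphi_N(0)$ converge. We add their limit to $\theta$, which is then an active phase of bulk or edge type. By Proposition \ref{model}, $\Psi_\theta$ exists, and $\Psi_\theta e^{\theta\sigma_3}=\O(|\z|^{1/4})$ at infinity.

Fix a large $R$. Apply Proposition \ref{apriori} on the scale $R\ell_N$, with $\Sigma_1$ an interval of the support on which $|\z|$ runs from $R$ to $2R$. Together with Lemma \ref{axis} this gives $|T_N(\z')^{-1}T_N(\z)|\le C$ for $|\z|=|\z'|=R$ and large $N$, with $C$ independent of $R$. The holomorphic matrix $H_N=\Psi_N\Psi_\theta^{-1}$ thus satisfies $H_N(\z')^{-1}H_N(\z)=\O(R^{1/2})$ on this torus, and hence on the bidisc. By Cauchy's estimate,
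\[
H_N(v)^{-1}H_N(u)=I+\O(|u-v|R^{-1/2})
\]
for $|u|,|v|\le R/2$. Letting $N$ and then $R$ tend to infinity in \eqref{CD} gives $K=K_\theta$.

\emph{Compact support.} Define the polynomial $W$ as in Definition \ref{models}(c). By \eqref{Kbound} and Vitali's theorem, $K_N\to K$ locally uniformly on $\C^2$. By \eqref{Kbound} and Lemma \ref{axis}, the entire function $K(u,v)e^{(W(u)+W(v))/2}$ has polynomial growth. It is therefore a polynomial, of degree $n$, say, in each variable. Fatou's lemma gives
\begin{equation}\label{fatou}
\int_\J K(u,s)^2\,ds\le K(u,u),
\end{equation}
so $W\to+\infty$ at the infinite ends of $\J$.

We now use the division property familiar from de Branges spaces. Let $f=\sum c_iK(\cdot,v_i)\not\equiv0$ vanish at $\lambda\in\C$. The functions $f_N=\sum c_iK_N(\cdot,v_i)$ are bounded in $L^2$ and have zeros $\lambda_N\to\lambda$. The kernel $K_N$ reproduces $f_N(s)/(s-\lambda_N)$. By the Cauchy-Schwarz inequality, the range $|s|>R$ contributes $\O(1/R)$ to the reproducing integral. Hence $K$ reproduces $f(s)/(s-\lambda)$, which in particular lies in the span of the $K(\cdot,v)$.

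Starting from degree $n$ and dividing repeatedly, we see that $K$ reproduces $Pe^{-W/2}$ for every $P$ of degree less than $n$. Since $K$ is symmetric, it has the stated form with some $t\ne0$, and \eqref{fatou} gives $t^2\le t$.
\end{proof}

\appendix
\section{Construction of the local models}

Here $\E$ is given by \eqref{E} for the phase $\theta$, with a cut-off that depends only on $\arg\z$ and is supported in thin sectors. By Lemma \ref{sign}, replacing $Le^{\theta\sigma_3}$ by $e^{\theta\sigma_3}\E$ does not affect \eqref{asy}. From Section \ref{s3} we use only Lemma \ref{jensen} and Proposition \ref{apriori}.

\begin{proposition}\label{model}
For every phase of bulk or edge type, $\Psi_\theta$ exists and is unique. There are $\e_0,\Lambda_0,C$, depending only on $m$, such that the following holds. Let $\theta$ be active, let the zeros of $p$ lie in $|\z|\le\e\le\e_0$, and suppose that $\Lambda=\e\min_{|\z|=2\e}|\theta'|\ge\Lambda_0$. For an island, $n$ then exists and $|n-\nu|\le C$. For all three types, with $\kappa=\e^{1/3}$, we have $A_i=\O(\kappa^i)$ and
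\[
\Psi_\theta e^{\theta\sigma_3}\E B^{-1}=I+\sum_{1\le i\le r}A_i\z^{-i}+\O\big((\kappa/|\z|)^{r+1}\big),\qquad|\z|\ge\kappa .
\]
The implied constants depend only on $m$, $i$ and $r$.
\end{proposition}

\begin{proof}
Rescale so that $\e=1$. A \emph{uniform expansion} will mean an asymptotic series in $1/\z$ whose coefficients and remainders are bounded in terms of $m$ and the order.

\emph{Step 1: a solution in a disc.} Let $\mu$ be the restriction of $\mu_\theta$ to $[-9,9]$, plus a uniform measure on $[10,11]$ chosen so that (H) holds. Let $g$ and $U$ belong to $\mu$. Put $w=e^{-2U-2\Re\theta}$ on $\J\cap[-9,9]$, $w=e^{-2U}$ on $[10,11]$, and $w=0$ elsewhere.

On $(-9,9)$ the function $\Im(\theta+g)_+$ is a constant $\beta_0$, so $\theta+g\mp i\beta_0$ is real and holomorphic in $|\z|<9$. Hence
\[
\Psi^0=Y_{\mu(\R)}[w]\,e^{-(\theta+g\mp i\beta_0)\sigma_3}
\]
is real and has the standard jump on $\J$ in that disc. By Proposition \ref{apriori} and Lemma \ref{axis}, $|\Psi^0e^{\theta\sigma_3}|\le C$ on $2\le|\z|\le8$.

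\emph{Step 2: a solution near infinity.} For bulk and edge phases let $s=0$ and $B^{(0)}=B$. For islands let $s\in\mathbb Z$ and $B^{(s)}=\z^{(s+\lfloor\nu\rfloor-\nu)\sigma_3}e^{\pm i\beta\sigma_3}$. Put $\mathcal W=B^{(s)}\E^{-1}(\db\E)(B^{(s)})^{-1}$ for $|\z|>2$, and $\mathcal W=0$ otherwise. Lemma \ref{sign} gives $\mathcal W=\O(e^{-c\Lambda|\z|^{1/2}})$ for fixed $s$.

Let $R$ be the solution provided by \eqref{small}. It is real, has determinant one and a uniform expansion, and tends to $I$ as $\Lambda\to\infty$. The function $\Psi^\infty=RB^{(s)}\E^{-1}e^{-\theta\sigma_3}$ has the standard jump on $\J$ in $|\z|>2$. Therefore $\Phi_s=\Psi^0(\Psi^\infty)^{-1}$ is real, holomorphic and uniformly bounded on $2<|\z|<8$.

\emph{Step 3: gluing.} We claim that for $\Lambda\ge\Lambda_0$ and some $|s|\le C$ there is a factorization $H\Phi_s=X$ with the following properties: $H$ is holomorphic in $|\z|<8$, $X$ is holomorphic in $2<|\z|\le\infty$, $X(\infty)=I$, and $|X|\le C$ for $|\z|\ge6$.

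If not, take a sequence of counterexamples of one type, with $\Lambda$ and $C$ tending to infinity. Along a subsequence $B^{(0)}\to B_*$ and $\Phi_s\to\Phi_*\z^{-s\sigma_3}$ for each $s$. Such factorizations are stable under small perturbations, so it suffices to factor $\Phi_*\z^{-s\sigma_3}$ for one $s$.

By Birkhoff's theorem \cite[Chapter 8]{PS}, every holomorphic $SL_2$-valued function on an annulus equals $H^{-1}\z^{j\sigma_3}X$ with $j\ge0$, where $H$ and $X$ are holomorphic and invertible inside and outside, respectively. So if $s$ fails, there is a row $h\ne0$, holomorphic in the disc, such that $(\xi_1,\xi_2)=h\Phi_*$ continues to the exterior with
\begin{equation}\label{null}
\xi_1=\O(\z^{s-1}),\qquad\xi_2=\O(\z^{-s-1}).
\end{equation}
Since $\Phi_*$ is real, we may take $h$ real.

We now use a variant of the vanishing lemma of \cite{DKMVZ}. For any real holomorphic row $h$ put $(\psi_1,\psi_2)=h\Psi^0$. Then $\Im(\psi_1\psi_2)_+$ equals $-\psi_1^2/2$ on $\J$ and $0$ on the rest of the axis. Cauchy's theorem gives $\Im\int_\alpha\psi_1\psi_2\,d\z\ge0$, where $\alpha$ is the upper semicircle from $5$ to $-5$. On $\alpha$ we have $\E\to I$ boundedly and almost everywhere. In the limit,
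\begin{equation}\label{pos}
\Im\int_\alpha\eta_1\eta_2\,d\z\ge0,\qquad(\eta_1,\eta_2)=h\Phi_*B_* .
\end{equation}

For bulk and edge phases, \eqref{null} with $s=0$ gives $\eta_1\eta_2=\O(\z^{-3/2})$, so $\alpha$ can be deformed to the rays $|\z|\ge5$ of the axis. There $(\eta_1\eta_2)_+$ equals $-i|\eta_{1+}|^2$ on the rays of the support and is real otherwise. By \eqref{pos}, $\eta_1$ and $\eta_2$ vanish on a ray. Thus $h=0$, a contradiction.

For islands, $\eta_1\eta_2=\xi_1\xi_2=\sum_{j\ge1}u_j\z^{-j-1}$. Apply \eqref{pos} to $(1+t\z^j)h$. This gives $2tu_j+t^2u_{2j}\ge0$ for all real $t$, so $u_j=0$. A failing $s$ therefore belongs to the set $\mathcal S_1$ for which \eqref{null} has a solution with $\xi_2=0$, or to the set $\mathcal S_2$ for which it has one with $\xi_1=0$.

The set $\mathcal S_1$ is bounded below. Indeed, $h$ is then $\xi_1$ times the first row of $\Phi_*^{-1}$, and the winding number of $\xi_1$ is at most $s-1$; apply the argument principle to a nonzero entry of $h$. Similarly $\mathcal S_2$ is bounded above. If $s\in\mathcal S_1$ and $s'\in\mathcal S_2$, the determinant of the two rows is entire, nonzero and $\O(\z^{s-s'-2})$, so $s\ge s'+2$. Hence $\mathcal S_1\cup\mathcal S_2\ne\mathbb Z$, and the claim is proved.

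\emph{Step 4: bulk and edge.} The function $\Psi_\theta=H\Psi^0=X\Psi^\infty$ has the standard jump in the whole plane, and $\Psi_\theta e^{\theta\sigma_3}\E B^{-1}=XR$ has a uniform expansion. Uniqueness follows from Liouville's theorem. Undoing the scaling multiplies $A_i$ by $\e^i$ and, for an edge, conjugates by $\e^{\pm\sigma_1/4}$. Since $\e^{i-1/2}\le\kappa^i$, the estimates follow. The construction did not use that $\e$ is small, and $\Lambda\to\infty$ as $\e\to\infty$ for a fixed phase. So $\Psi_\theta$ always exists.

\emph{Step 5: islands.} From now on $g$ belongs to $\mu_\theta$, and $\pi_j,h_j$ belong to $e^{-W}$. Put
\[
F_j=\pi_je^{-g}\z^{\nu-j},\qquad\tilde F_j=h_j^{-1}\hat\pi_je^{g}\z^{j+1-\nu},\qquad\tilde F_{-1}=1/F_0 .
\]
The matrix $H\Psi^0e^{W\sigma_3/2}=X\Psi^\infty e^{W\sigma_3/2}$ solves the Fokas-Its-Kitaev problem of degree $n_0=s+\lfloor\nu\rfloor$. Its first entry is entire, so $n_0\ge0$, and the matrix equals $Y_{n_0}[e^{-W}]$. The uniform expansion of $XR$ gives
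\begin{equation}\label{n0}
|n_0-\nu|\le C,\qquad h_{n_0}\le C,\qquad h_{n_0-1}\ge c,\qquad|F_{n_0}|\le C\ \text{ for }|\z|\ge6 .
\end{equation}

Let $t_0\in[-1,1]$ minimize $\Re\theta$ on $\J$. On an interval $I\subset\J\cap[-1,1]$ of length $\Lambda^{-2}$ containing $t_0$, we have $\Re\theta\le\Re\theta(t_0)+C$. Apply Lemma \ref{jensen} to $I\cup\supp\mu_\theta$, and Lemma \ref{sign} to $\theta-\Re\theta(t_0)$. For any fixed $C_1$ and real $P$ with $\deg P\le\nu+C_1$ we obtain
\begin{equation}\label{tail}
|P(\z)^2e^{-W(\z)}|\le Ce^{-c\Lambda|\z|^{1/2}}\int_\J P^2e^{-W}
\end{equation}
for $|\z|\ge2$ in thin sectors along $\J$. For large $\Lambda$ it follows that $\|tP\|\le3\|P\|$ in $L^2(e^{-W})$. So for $j\le\nu+C_1$ the zeros of $\pi_j$ lie in $[-3,3]$, and $h_j\le9h_{j-1}$.

By interlacing, $F_{j-1}/F_j$ is a convex combination of functions $\z/(\z-t)$ with $|t|\le3$. It lies within $3/4$ of $1$ for $|\z|\ge7$. With \eqref{n0}, all $F_j$ with $|j-\nu|\le C_1$ are bounded there. They have no zeros there and equal $1$ at infinity, so Harnack's inequality bounds $1/F_j$ for $|\z|\ge8$. By orthogonality,
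\[
F_j\tilde F_j=\frac1{h_j}\int_\J\frac\z{\z-t}\,\pi_j(t)^2e^{-W(t)}dt .
\]
Tilt the rays $|t|\ge2$ slightly away from $\z$ and use \eqref{tail}. This shows that the integral has a uniform expansion. Hence $F_j$ and $\tilde F_j$ have uniform expansions with leading term $1$.

Now undo the scaling. This multiplies $h_j$ by $\e^{2(j-\nu)+1}$, so that $h_j\le9\e^2h_{j-1}$. By \eqref{n0}, $h_j\le C\e$ for $j=\max(n_0,\lceil\nu\rceil)$. Likewise $h_j\ge c/\e$ for $j=\min(n_0,\lfloor\nu\rfloor)-1$. For small $\e_0$, therefore, $n$ exists and $|n-\nu|\le C$.

The numbers $a=h_n/2\pi$ and $b=2\pi/h_{n-1}$ are bounded, $ab\le9\e^2$, and
\[
\Psi_\theta e^{\theta\sigma_3}B^{-1}=\mat{F_n&a\tilde F_n/\z\\ bF_{n-1}/\z&\tilde F_{n-1}}\mat{1&a/\z\\ b/\z&1+ab/\z^2}^{-1}.
\]
The expansions of $F_j,\tilde F_j$ are now in powers of $\e/\z$. Thus every term and remainder on the right, other than $I$, has the form $\O(1)\z^{-i}(\e/\z)^j$ with $i\le2$ and $j\ge1$. For these indices $\e^j\le\kappa^{i+j}$. Finally, $B\E B^{-1}-I$ is smaller than every power of $\e/|\z|$ for $|\z|\ge\kappa$. This completes the proof.
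\end{proof}

\begin{thebibliography}{99}
\bibitem{BL} M. Bertola, S. Y. Lee, First colonization of a spectral outpost in random matrix theory, Constr. Approx. 30 (2009).
\bibitem{BLM} M. Bertola, S. Y. Lee, M. Y. Mo, Mesoscopic colonization of a spectral band, arXiv:0904.1171.
\bibitem{BI} P. Bleher, A. Its, Double scaling limit in the random matrix model: the Riemann-Hilbert approach, Comm. Pure Appl. Math. 56 (2003).
\bibitem{Cl} T. Claeys, The birth of a cut in unitary random matrix ensembles, arXiv:0711.2609.
\bibitem{CIK} T. Claeys, A. Its, I. Krasovsky, Higher order analogues of the Tracy-Widom distribution and the Painlev\'e II hierarchy, arXiv:0901.2473.
\bibitem{CK} T. Claeys, A. B. J. Kuijlaars, Universality of the double scaling limit in random matrix models, Comm. Pure Appl. Math. 59 (2006).
\bibitem{CKV} T. Claeys, A. B. J. Kuijlaars, M. Vanlessen, Multi-critical unitary random matrix ensembles and the general Painlev\'e II equation, arXiv:math-ph/0508062.
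\bibitem{CV} T. Claeys, M. Vanlessen, Universality of a double scaling limit near singular edge points in random matrix models, arXiv:math-ph/0607043.
\bibitem{DDL} D. Dai, J.-H. Du, C. Lu, Asymptotics of Hankel determinants for potentials with singular edge points, arXiv:2609.26412.
\bibitem{DKM} P. Deift, T. Kriecherbauer, K. T-R McLaughlin, New results on the equilibrium measure for logarithmic potentials in the presence of an external field, J. Approx. Theory 95 (1998).
\bibitem{DKMVZ} P. Deift, T. Kriecherbauer, K. T-R McLaughlin, S. Venakides, X. Zhou, Uniform asymptotics for polynomials orthogonal with respect to varying exponential weights and applications to universality questions in random matrix theory, Comm. Pure Appl. Math. 52 (1999).
\bibitem{DZ} P. Deift, X. Zhou, A steepest descent method for oscillatory Riemann-Hilbert problems, Ann. of Math. 137 (1993).
\bibitem{EKS} P. Eichelsbacher, T. Kriecherbauer, K. Sch\"uler, Precise deviations results for the maxima of some determinantal point processes: the upper tail, arXiv:1603.04328.
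\bibitem{FIK} A. S. Fokas, A. R. Its, A. V. Kitaev, The isomonodromy approach to matrix models in 2D quantum gravity, Comm. Math. Phys. 147 (1992).
\bibitem{HM} J. Hubbard, H. Masur, Quadratic differentials and foliations, Acta Math. 142 (1979).
\bibitem{KSSV} T. Kriecherbauer, K. Schubert, K. Sch\"uler, M. Venker, Global asymptotics for the Christoffel-Darboux kernel of random matrix theory, Markov Process. Related Fields 21 (2015).
\bibitem{KM} A. B. J. Kuijlaars, K. T-R McLaughlin, Generic behavior of the density of states in random matrix theory and equilibrium problems in the presence of real analytic external fields, Comm. Pure Appl. Math. 53 (2000).
\bibitem{LMZ} J. Liu, Q. Mao, L. Zhang, Edgeworth expansions of extreme eigenvalue distributions for random unitary ensembles, arXiv:2609.39169.
\bibitem{MM} K. T-R McLaughlin, P. D. Miller, The $\db$ steepest descent method for orthogonal polynomials on the real line with varying weights, arXiv:0805.1980.
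\bibitem{Mo} M. Y. Mo, The Riemann-Hilbert approach to double scaling limit of random matrix eigenvalues near the ``birth of a cut'' transition, arXiv:0711.3208.
\bibitem{PS} A. Pressley, G. Segal, \emph{Loop Groups}, Oxford University Press, 1986.
\bibitem{T} V. Totik, \emph{Weighted Approximation with Varying Weight}, Lecture Notes in Math. 1569, Springer, 1994.
\bibitem{W} H. Widom, Extremal polynomials associated with a system of curves in the complex plane, Adv. Math. 3 (1969).
\end{thebibliography}
\end{document}
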